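\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\ff}{\mathfrak f}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\tO}{\widetilde O}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Sharp threshold for uniqueness of conservative solutions]
{The sharp H\"older threshold for uniqueness of conservative solutions
to the full wave system of nematic liquid crystals}
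\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional wave system for a director field with
Oseen--Frank energy. When the splay and twist constants are equal, energy
conservative solutions are known to be unique. We prove that uniqueness fails
whenever these constants differ. A single small datum, of class $C^{1,\alpha}$
for every $\alpha<1/3$, generates a continuum of continuously differentiable
conservative solutions. The exponent is sharp. In the strictly hyperbolic
region, data of class $C^{1,1/3}$ and of any size have a locally unique
conservative solution. Under a metric which transports each of the four wave
families separately, the flow is Lipschitz for $\alpha>1/3$ and H\"older for
$\alpha=1/3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mathbf n\in\mathbb S^2$ be a director field governed by the variational
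principle
\[
\delta\int\Big(|\mathbf n_t|^2-K_1(\nabla\cdot\mathbf n)^2
-K_2(\mathbf n\cdot\nabla\times\mathbf n)^2
-K_3|\mathbf n\times(\nabla\times\mathbf n)|^2\Big)\,d\mathbf x\,dt=0 ,
\]
where $K_1,K_2,K_3>0$ are the splay, twist and bend constants. Suppose that
$\mathbf n=(\cos\vp,\sin\vp\cos\psi,\sin\vp\sin\psi)$ depends only on $t$ and
$x=x_1$. The Euler--Lagrange equations, derived by Al\`\i\ and Hunter
\cite{AH}, are
\begin{equation}\label{sys}
\begin{cases}
\vp_{tt}-(a^2\vp_x)_x=-aa'\vp_x^2-q^2bb'\psi_x^2+qq'(\psi_t^2-b^2\psi_x^2),\\
(q^2\psi_t)_t-(q^2b^2\psi_x)_x=0.
\end{cases}
\end{equation}
Here $a,b>0$ and $q$ are the functions of $\vp$ given by
\[
a^2=K_1\sin^2\vp+K_3\cos^2\vp,\qquad b^2=K_2\sin^2\vp+K_3\cos^2\vp,
\qquad q=\sin\vp .
\]
We prescribe data of finite energy,
\begin{equation}\label{ID}
(\vp,\psi,\vp_t,\psi_t)|_{t=0}=(\vp_0,\psi_0,\vp_1,\psi_1),\qquad
\vp_0',\ \psi_0',\ \vp_1,\ \psi_1\in L^2(\R).
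\end{equation}
Unless stated otherwise, we assume that $K_1\ne K_2$ and that $\vp_0$ takes
values in a compact subset of $(0,\pi)$. The four characteristic speeds
\[
\lambda_0=-a,\qquad \lambda_1=a,\qquad \lambda_2=b,\qquad \lambda_3=-b
\]
are then distinct. We ask whether conservation of energy singles out one
solution of \eqref{sys}--\eqref{ID}.

\subsection{Physical background}
System \eqref{sys} describes orientation waves in a nematic liquid crystal
when rotational inertia dominates viscosity. Splay waves travel with speeds
$\pm a$, and twist waves with speeds $\pm b$. Real materials typically have
$K_2<K_1$, see \cite{AH}.

\smallskip\noindent{\bf Planar deformations.}
If $\psi$ is constant, \eqref{sys} is the variational wave equation
$\vp_{tt}-a(a\vp_x)_x=0$ of \cite{HS}. Its solutions develop cusps \cite{GHZ}.
Global conservative solutions were constructed by Bressan and Zheng \cite{BZ},
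and shown to be unique by Bressan, Chen and Zhang \cite{BCZ}. Bressan and Chen
\cite{BC} found a Finsler type transport metric under which the flow is
Lipschitz. Cai, Chen and Shen \cite{CCS} extended this metric to general scalar
variational wave equations, for which uniqueness is proved in \cite{CCDS}.

\smallskip\noindent{\bf Equal splay and twist constants.}
If $K_1=K_2$, then $a=b$, and there are still only two characteristic
directions. Existence \cite{ZZ10,CZZ}, uniqueness \cite{CCD} and Lipschitz
dependence \cite{CCS2} are known for all data of finite energy.

\smallskip\noindent{\bf The full system.}
Zhang and Zheng \cite{ZZ12} constructed global conservative solutions of
systems of the form \eqref{sys} with $a<b$. To our knowledge, the uniqueness of
conservative solutions has remained open for $K_1\neq K_2$. The energy method
\cite{HKM} gives local well-posedness in $H^s\times H^{s-1}$ for $s>3/2$. On
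the H\"older scale this corresponds to $C^{1,\alpha}$ with $\alpha>1/2$.

\subsection{Main results of this paper}

\begin{Definition}[Weak solution]\label{weakdef}
A continuous pair $(\vp,\psi)$ on $[0,T]\times\R$ is a {\bf weak solution} of
\eqref{sys}--\eqref{ID} if the following hold.
\begin{itemize}
\item[(i)] The range of $\vp$ lies in a compact subset of $(0,\pi)$, and the
first derivatives of $\vp,\psi$ belong to $L^\infty(0,T;L^2(\R))$.
\item[(ii)] The equations \eqref{sys} hold in distributions. The data are
attained pointwise by $(\vp,\psi)$, and weakly in $L^2$ by $(\vp_t,\psi_t)$.
\end{itemize}
The solution is {\bf of class $C^{1,\alpha}$} if its first derivatives are
bounded and uniformly $\alpha$-H\"older. The data are of class $C^{1,\alpha}$
if the same is true of $\vp_0',\psi_0',\vp_1,\psi_1$.
\end{Definition}

A weak solution is conservative if the energy of each wave family obeys its
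balance law, see Definition \ref{consdef}. Every solution of class
$C^{1,\alpha}$ is conservative, and its energy never concentrates. Our first
result answers the uniqueness question in the negative.

\begin{Theorem}[Non-uniqueness]\label{thm_non}
Let $K_1\neq K_2$ and $T>0$. For all but finitely many $\vp_*\in(0,\pi)$ there
is an initial datum with the following properties.
\begin{itemize}
\item[(i)] It equals $(\vp_*,0,0,0)$ outside a compact set, it is smooth for
$x\ne0$, and it is of class $C^{1,\alpha}$ for every $\alpha<1/3$. For any given
$\alpha<1/3$, it can be taken arbitrarily close to $(\vp_*,0,0,0)$ in
$C^{1,\alpha}\times C^\alpha$.
\item[(ii)] The problem \eqref{sys}--\eqref{ID} has a continuum of conservative
solutions on $[0,T]$, all of class $C^{1,\alpha}$ for every $\alpha<1/3$. Two of
them differ on every interval $[0,\tau]$, $\tau>0$.
\item[(iii)] Each of these solutions is a $C^1$ limit of smooth solutions, whose
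data converge to the given datum in $C^{1,\alpha}\times C^\alpha$ for every
$\alpha<1/3$.
\end{itemize}
\end{Theorem}

The second result shows that the exponent is sharp, and settles the endpoint.

\begin{Theorem}[Uniqueness and stability]\label{thm_uni}
Let $K_1\ne K_2$ and $1/3\le\alpha\le1$.
\begin{itemize}
\item[(i)] Data of class $C^{1,\alpha}$ have a solution of class $C^{1,\alpha}$
on some interval $[0,T]$. On any interval where such a solution exists, it is
the only conservative solution with these data.
\item[(ii)] For two solutions of class $C^{1,\alpha}$ on $[0,T]$, the transport
distance $d(t)$ of Definition \ref{def_d} satisfies
\[
d(t)\le C\,d(0)^{\theta},\qquad 0\le t\le T,
\]
with $\theta=1$ if $\alpha>1/3$, and with some $\theta>0$ if $\alpha=1/3$.
\end{itemize}
The constants depend only on the $K_j$, $\alpha$, $T$, the ranges of the angles
$\vp$, and the $C^\alpha$ norms of the first derivatives of the two solutions.
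\end{Theorem}

Together with \cite{CCD}, Theorem \ref{thm_non} shows that conservation of
energy selects a unique solution for all finite energy data if and only if
$K_1=K_2$. Theorem \ref{thm_uni} requires no smallness. It does not cover
solutions which reach the poles $\sin\vp=0$, where strict hyperbolicity is lost.

Section \ref{sec_prev} recalls the balance laws and the known results, and
Section \ref{sec_idea} explains the ideas. Theorem \ref{thm_uni} is proved in
Sections \ref{sec_metric} and \ref{sec_weak}, and Theorem \ref{thm_non} in
Sections \ref{sec_shift} and \ref{sec_non}.

\section{Previous existence and uniqueness results}\label{sec_prev}

We use the Riemann variables
\[
R_0=\vp_t+a\vp_x,\quad R_1=\vp_t-a\vp_x,\quad
R_2=q(\psi_t-b\psi_x),\quad R_3=q(\psi_t+b\psi_x),
\]
the derivatives $D_i=\partial_t+\lambda_i\partial_x$, and the notation
\[
A=\frac{a'}{4a},\quad B=\frac{b'}{4b},\quad \Gamma=\frac{q'}q+2B,\quad
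\kappa=\frac ba,\quad F=\Gamma R_2R_3-B(R_2^2+R_3^2).
\]
Then $2\vp_t=R_0+R_1$, $2a\vp_x=R_0-R_1$, and
\[
2D_2\vp=(1+\kappa)R_0+(1-\kappa)R_1,\qquad
2D_3\vp=(1-\kappa)R_0+(1+\kappa)R_1 .
\]
System \eqref{sys} becomes $D_iR_i=\cN_i$, with
\begin{equation}\label{Ri}
\begin{aligned}
\cN_0&=A(R_0^2-R_1^2)+F,&\qquad \cN_2&=(2BR_2-\Gamma R_3)D_3\vp,\\
\cN_1&=A(R_1^2-R_0^2)+F,& \cN_3&=(2BR_3-\Gamma R_2)D_2\vp .
\end{aligned}
\end{equation}
Every weak solution satisfies these equations in the divergence form
\begin{equation}\label{Qi}
(R_i)_t+(\lambda_iR_i)_x=Q_i:=\cN_i+(\lambda_i)_xR_i .
\end{equation}
In particular $Q_0=Q_1=Q:=F-A(R_0-R_1)^2$, which is the right side of the first
equation of \eqref{sys}. For smooth solutions,
\begin{equation}\label{bal}
(R_i^2)_t+(\lambda_iR_i^2)_x=G_i:=2R_i\cN_i+(\lambda_i)_xR_i^2 .
\end{equation}
Explicitly,
\begin{equation}\label{Gi}
\begin{aligned}
G_0&=2A(R_0^2R_1-R_0R_1^2)+2R_0F,&\quad
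G_2&=2B(R_0+R_1)R_2^2-2\Gamma R_2R_3D_3\vp,\\
G_1&=2A(R_1^2R_0-R_1R_0^2)+2R_1F,&
G_3&=2B(R_0+R_1)R_3^2-2\Gamma R_2R_3D_2\vp .
\end{aligned}
\end{equation}
The identity $\sum G_i=0$ expresses conservation of energy. We shall often use
that \emph{no cube $R_j^3$ occurs in \eqref{Gi}}. The next definition is modeled
on those in \cite{BCZ,CCS}.

\begin{Definition}\label{consdef}
A weak solution is {\bf conservative} if $G_i\in L^1([0,T]\times\R)$ and there
are nonnegative measures $\mu_i^t$, $0\le i\le3$, of bounded mass and weakly
continuous in $t$, with the following properties.
\begin{itemize}
\item[(i)] $\mu_i^0=R_i^2(0,x)\,dx$, and for a.e.\ $t$ the absolutely continuous
part of $\mu_i^t$ is $R_i^2(t,x)\,dx$.
\item[(ii)] $(\mu_i)_t+(\lambda_i\mu_i)_x=G_i$ in distributions.
\end{itemize}
\end{Definition}

With two speeds, conservative solutions are defined by two measures, for the
forward and backward energy. We quote the known result only for comparison.

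\begin{Theorem}[Existence \cite{CZZ} and uniqueness \cite{CCD}]
If $K_1=K_2$, every datum of finite energy has exactly one global conservative
solution $\mathbf n(t,x)$, in the sense of \cite{CCD}.
\end{Theorem}

\begin{Remark}\rm
The abstract of \cite{ZZ12} also reports continuous dependence on the data. We
have not compared the hypotheses of that statement with ours. By Theorem
\ref{thm_non}(iii), at the datum constructed here, convergence of smooth data in
$H^1\times L^2$ or in $C^1\times C^0$ does not imply convergence of the whole
sequence of solutions.
\end{Remark}

We also need the classical local theory, see \cite{Ho}. Smooth data have a
unique smooth solution, which depends continuously on parameters. It can be
continued as long as $\vp$ stays in a compact subset of $(0,\pi)$ and the first
and second derivatives stay bounded. The following consequences are standard.

\begin{Lemma}\label{lem_loc}
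Let the data be of class $C^{1,\alpha}$, $0<\alpha\le1$.
\begin{itemize}
\item[(i)] A weak solution with $R=(R_0,\dots,R_3)\in L^\infty$ is conservative
and of class $C^{1,\alpha}$. Moreover
$\|R\|_{C^\alpha}\le C(1+\|R(0)\|_{C^\alpha})$, where $C$ depends on $T$,
$\|R\|_\infty$ and the range of $\vp$.
\item[(ii)] Such a solution exists for $T=c/\|R(0)\|_\infty$ and satisfies
$\|R\|_\infty\le2\|R(0)\|_\infty$. Here $c>0$ depends on the range of $\vp_0$.
The solution is smooth if the data are smooth.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Since $\vp$ is Lipschitz, the characteristic flows are bi-Lipschitz. Regard
$D_iR_i=\cN_i$ as a semilinear system with given Lipschitz coefficients. It is
equivalent to its integral form along characteristics. Bounded solutions of the
integral form are unique and are given by Picard iteration, so $R$ is
continuous. The chain rule along characteristics gives \eqref{bal}. The spatial
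modulus of continuity $\varpi(t,r)$ of $R$ is subadditive in $r$, and therefore
\[
\varpi(t,r)\le C\varpi(0,r)+C\int_0^t\big(\varpi(s,r)+r\big)\,ds .
\]
Gronwall's lemma gives the H\"older bound in $x$. The bound in $t$ follows
because $D_iR_i$ is bounded.

(ii) For smooth data, the inequalities $|D_iR_i|\le C|R|^2$ and $|\vp_t|\le|R|$
control $R$ and the range of $\vp$ on $[0,T]$. Part (i) with $\alpha=1$ controls
the second derivatives. For general data, mollify and use (i) and the
Arzel\`a--Ascoli theorem.
\end{proof}

\section{Main ideas}\label{sec_idea}

This section is heuristic and is not used in the proofs.

\subsection{Why does a third family matter?}
Our starting point is the double transport idea of \cite{BC,CCS}. To compare two
solutions, one transports the waves and the energy of each family separately.
Interactions between families are controlled by interaction potentials, and one
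accounts for the relative shift between the families.

With two families, any pair of constant shifts is produced by a translation of
the $(t,x)$ plane. With three families this is no longer true. Let
$\sum k_i=\sum k_i\lambda_i=0$, where $i=1,2,3$. If the $i$-th family is shifted
by $w_i$, no translation can remove the \emph{relative shift} $\sum k_iw_i$.

Now take three waves of amplitude $\ve$ and phases $Nk_i(x-\lambda_it)$. They
are resonant in the sense of \cite{MR,JMR}. Through the term $R_1R_2R_3$ in
\eqref{Gi}, they exchange energy at a rate proportional to
\[
\ve^3\sin\Big(N\sum k_iw_i\Big).
\]
The exchanged energy forces $\vp$. This changes the speeds, and hence the
shifts. For $\ve=N^{-\alpha}$, the gain of this loop is $\ve^3N=N^{1-3\alpha}$.

\subsection{How are the two theorems proved?}
For $\alpha\ge1/3$, we measure the transport of $R_i\,dx$ and $R_i^2\,dx$ by a
Kantorovich--Rubinstein norm localized at every scale. A local version of the
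interaction potential controls products of two families. Products of three
families are split by scales, in the spirit of the commutator identity of
Constantin, E and Titi \cite{CET}. At $\alpha=1/3$ all scales contribute
equally, and only a logarithm is lost.

For $\alpha<1/3$, we let resonant triples collide at a sequence of points
$(T_n,0)\to(0,0)$. Let $s_n$ be the normalized energy exchanged in the $n$-th
collision. We tune the frequencies so that the relative shift caused by the
preceding collision gives
\[
s_n=\sin\big(\tfrac\pi2s_{n+1}\big)+o(1).
\]
The map $s\mapsto\sin(\pi s/2)$ has two stable fixed points $\pm1$, and the data
do not determine which one is followed.

\begin{Remark}\rm
Non-uniqueness from a lacunary datum, through a cascade from infinite frequency,
was obtained for the Navier--Stokes equations by Coiculescu and Palasek
\cite{CP}. Truncating a multiscale datum, seeding its finest scale and passing to
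the limit is also the strategy of \cite{Co} for the Euler equations. The
mechanisms there differ from the feedback through characteristic speeds used
here. In one space dimension, Chen, Vasseur and Yu \cite{CVY} obtained non-unique
continuous solutions of certain $2\times2$ conservation laws by convex
integration. The solutions constructed here are limits of exact smooth
solutions.
\end{Remark}

\section{The transport metric for H\"older solutions}\label{sec_metric}

In this section we prove Theorem \ref{thm_uni}(ii). For a bounded function $v$
on $\R$, set
\[
\|v\|_*=\sup\ r^{-1/3}\Big|\int v\chi\,dx\Big| .
\]
The supremum is over $0<r\le1$ and over all $\chi$ which are supported in an
interval of length $r$ and have Lipschitz constant at most $1/r$.

\begin{Definition}\label{def_d}
The distance at time $t$ between two solutions $(\vp,\psi)$ and
$(\hat\vp,\hat\psi)$ is
\[
d(t)=\|(\vp-\hat\vp)(t)\|_\infty+\sum_{i=0}^3\Big(\|(R_i-\hat R_i)(t)\|_*
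+\|(R_i^2-\hat R_i^2)(t)\|_*\Big).
\]
\end{Definition}

It vanishes exactly when the two states agree up to an additive constant in
$\psi$. If $g$ is supported in an interval of length $O(r)$ and
$|g|+r|g'|\le m$, a partition of unity gives
\begin{equation}\label{test}
\Big|\int vg\,dx\Big|\le Cm\,r^{1/3}\|v\|_* .
\end{equation}
Let $\chi_1$ be a fixed tent function on $[0,1]$. For Lipschitz $f$ we have
\begin{equation}\label{hold}
\|f\|_{C^{1/3}}\le C\|f'\|_*+C\sup_x\Big|\int f(y)\chi_1(y-x)\,dy\Big| .
\end{equation}
Indeed, let $f_r(x)$ be the mean of $f$ on $[x,x+r]$. Both $f_r(x)-f_{r/2}(x)$
and $f_r(x+r)-f_r(x)$ are integrals of $f'$ against tent functions to which
\eqref{test} applies. Summing over dyadic scales, we get
$|f(x+r)-f(x)|\le Cr^{1/3}\|f'\|_*$ for $r\le 1$, and \eqref{hold} follows.

\subsection{Transport of one family}
We work on a strip $[t_0,t_0+\tau]\times\R$ with $\tau\le1$. The letter $J$
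denotes a subinterval of $[t_0,t_0+\tau]$, and functions on $J\times\R$ are
integrated over $J\times\R$.

For $0<r\le\tau$, an \emph{$r$-bump} is a function $\chi\in C^2(J\times\R)$,
with $|J|\le r$, which vanishes for $x$ outside an interval of length $r$ and
satisfies $|\chi|+r|\nabla\chi|+r^2|\nabla^2\chi|\le1$. For $\ff=f-w_x$ with
$f,w$ bounded, put
\[
\langle\ff,g\rangle=\iint(fg+wg_x),\qquad
[\ff]=\sup\big\{r^{-4/3}|\langle\ff,\chi\rangle|:\ 0<r\le\tau,\
\chi\text{ an $r$-bump}\big\}.
\]
Since $\int\chi_x\,dx=0$,
\begin{equation}\label{triv}
[f-w_x]\le\|f\|_\infty+\sup_t\|w(t)\|_{C^{1/3}} .
\end{equation}

\begin{Lemma}\label{lem_lip}
Let $g$ be Lipschitz on $J\times\R$, with $|g|+r|\nabla g|\le m$ and $r\le\tau$.
If its support is covered by $n$ squares of side $r$, then
$|\langle\ff,g\rangle|\le Cnm\,r^{4/3}[\ff]$.
\end{Lemma}

\begin{proof}
Extend $g$ constantly in $t$ outside $J$, and let $g_s$ be its mollification at
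scale $s$. Then $g=g_r+\sum(g_{s/2}-g_s)$ in $W^{1,1}(J\times\R)$, where
$s=r,r/2,\dots$. A partition of unity splits the term at scale $s$ into at most
$Cn(r/s)^2$ functions, each equal to $Cms/r$ times an $s$-bump. Finally,
$\sum(r/s)s^{4/3}\le Cr^{4/3}$.
\end{proof}

Let $v$ be bounded and continuous, and suppose that
\begin{equation}\label{veq}
v_t+(\lambda v)_x=\ff ,
\end{equation}
where $\lambda$ is bounded and Lipschitz. We write
\[
\tn v=\sup_t\|v(t)\|_*+\tau^{1/3}[\ff].
\]
The constants below do not depend on $\tau$.

\begin{Lemma}\label{lem_tr}
We have $\sup_t\|v(t)\|_*\le C\|v(t_0)\|_*+C\tau^{1/3}[\ff]$.
\end{Lemma}

\begin{proof}
Let $\chi$ be a test function at scale $r\le1$ in the definition of
$\|\cdot\|_*$. Solve $g_t+\lambda g_x=0$ on $[t_0,t]$ with $g(t)=\chi$. Then
$|g|+r|\nabla g|\le C$, the support of $g$ lies in a tube of width $Cr$, and
\[
\int v(t)\chi\,dx=\int v(t_0)g(t_0)\,dx+\langle\ff,g\rangle .
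\]
If $r\le\tau$, cover the tube by $C\tau/r$ squares of side $r$. If $r>\tau$,
cover it by $Cr/\tau$ squares of side $\tau$. In both cases Lemma \ref{lem_lip}
gives $|\langle\ff,g\rangle|\le Cr^{1/3}\tau^{1/3}[\ff]$. The other term is
bounded by \eqref{test}.
\end{proof}

\subsection{Interactions of two and three families}
A bounded Lipschitz speed $\tl$ is called \emph{transversal} if
$|\lambda-\tl|\ge c>0$ on the strip.

\begin{Lemma}\label{lem_bi}
Let $\tl$ be transversal and $|J|\le r\le\tau$. Let $U$ be continuous on
$J\times\R$ and vanish for $x$ outside an interval of length $r$. If
$|U|+r|U_t+(\tl U)_x|\le m$, then
\[
\Big|\iint vU\Big|\le Cm\,r^{4/3}\tn v .
\]
\end{Lemma}

\begin{proof}
The function $V=U/(\lambda-\tl)$ satisfies the same bound as $U$, with $Cm$ in
place of $m$. Define the interaction potential $P$ and its source $E$ by
\[
P=\int_{-\infty}^xV\,dy,\qquad
E=P_t+\tl P_x=\int_{-\infty}^x\big(V_t+(\tl V)_y\big)\,dy .
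\]
Then $|P|+r|\nabla P|\le Cmr$ and $|E|+r|E_x|\le Cm$. Moreover
$P_t+\lambda P_x=U+E$. Let $\zeta(x)$ be a smooth cutoff at scale $r$, equal to
$1$ on the support of $U$. Testing \eqref{veq} with $\zeta P$ gives
\[
\iint vU=\Big[\int v\zeta P\,dx\Big]_{\inf J}^{\sup J}
-\langle\ff,\zeta P\rangle-\iint v\,(\lambda\zeta'P+\zeta E).
\]
By \eqref{test}, the first and third terms are at most
$Cmr^{4/3}\sup_t\|v(t)\|_*$. By Lemma \ref{lem_lip}, the second is at most
$Cmr^{7/3}[\ff]$. Since $r\le\tau^{1/3}$, the lemma follows.
\end{proof}

A \emph{transversal wave} is a function $U\in C^\alpha$ on the strip such that
$U_t+(\tl U)_x$ is bounded for some transversal $\tl$. The constants in the next
lemma depend on these bounds.

\begin{Lemma}\label{lem_tri}
Let $U,V$ be transversal waves, possibly with different speeds. Then
$[vU]\le C\tn v$. If $\alpha>1/3$, then also $[vUV]\le C\tn v$. If
$\alpha=1/3$, then for every integer $n\ge1$,
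\[
[vUV]\le C(1+n\tau^{2/3})\tn v+C\,2^{-2n/3}\|v\|_\infty .
\]
\end{Lemma}

\begin{proof}
Let $\chi$ be an $r$-bump. The first claim is Lemma \ref{lem_bi} applied to
$U\chi$.

Extend $U$ constantly in $t$. Let $U_s$ be its mollification at scale $s$, and
let $U^s=U-U_s$. Then
\[
|U_{s/2}-U_s|+s|\nabla U_s|\le Cs^\alpha,\qquad
|U^s|+s\big|(U^s)_t+(\tl U^s)_x\big|\le Cs^\alpha .
\]
The same holds for $V$, with its own speed. With $\rho=2^{-n}r$ we have the
identity
\[
UV=U_rV+U^rV_r
+\sum_{s=r,\,r/2,\dots,\,2\rho}\Big((U_{s/2}-U_s)V^s+U^{s/2}(V_{s/2}-V_s)\Big)
+U^\rho V^\rho .
\]
Every term except the last is a smooth function times a single transversal wave.
Multiply by $v\chi$ and integrate. By Lemma \ref{lem_bi}, the first two terms
contribute at most $Cr^{4/3}\tn v$.

For the term at scale $s$, use a partition of unity with $C(r/s)^2$ pieces of
size $s$. Lemma \ref{lem_bi} applies to each piece with $m=Cs^{2\alpha}$. This
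term therefore contributes at most
\[
C(r/s)^2s^{2\alpha}s^{4/3}\tn v=Cr^2s^{2\alpha-2/3}\tn v .
\]
The last term contributes at most $Cr^2\rho^{2\alpha}\|v\|_\infty$. If
$\alpha>1/3$, the sum over $s$ converges and we let $n\to\infty$. If
$\alpha=1/3$, there are $n$ equal terms, and $r^2\le r^{4/3}\tau^{2/3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_uni}(ii)}
Assume first that $d(t_0)$ and $\tau$ are small. On the strip we have
$|\vp-\hat\vp|\le d(t_0)+C\tau$. Hence, for $k\ne j$, both $\lambda_k(\vp)$ and
$\lambda_k(\hat\vp)$ are transversal to $\lambda_j(\vp)$.

Write $\Delta f=f-\hat f$. By \eqref{Qi} and \eqref{bal}, the eight functions
$v=\Delta R_i$ and $v=\Delta(R_i^2)$ solve \eqref{veq} with
$\lambda=\lambda_i(\vp)$. Their sources are, respectively,
\[
\ff=\Delta Q_i-(\hat R_i\Delta\lambda_i)_x,\qquad
\ff=\Delta G_i-(\hat R_i^2\Delta\lambda_i)_x .
\]
Set $\cX=\sup_t\|\Delta\vp(t)\|_\infty+\sum\tn v$, the sum being over these
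eight functions. It is finite by \eqref{triv}.

\smallskip\noindent{\bf 1. The angle.}
Let $\mathcal A'=a$ and $f=\mathcal A(\vp)-\mathcal A(\hat\vp)$. Then
\[
2f_x=\Delta R_0-\Delta R_1,\qquad
2f_t=a(\vp)(\Delta R_0+\Delta R_1)+O(|\Delta\vp|).
\]
Test the second identity with translates of $\chi_1$ and use \eqref{hold}. This
gives
\begin{equation}\label{angle}
\|f(t)\|_{C^{1/3}}\le C\Big(d(t_0)+\tau\cX+\sum\|v(t)\|_*\Big)\le C\cX .
\end{equation}
The functions $\Delta\vp$ and $\Delta\lambda_i$ are products of $f$ with bounded
Lipschitz functions, so they satisfy the same bounds.

\smallskip\noindent{\bf 2. The sources.}
By \eqref{triv} and \eqref{angle}, the terms with $\Delta\lambda_i$ contribute
at most $C\cX$ to $[\ff]$. So do the terms in which $\Delta$ falls on a
coefficient. In the remaining terms, a Lipschitz coefficient multiplies one of
\begin{align*}
&\Delta(R_j^2),\qquad
\Delta(R_jR_k)=R_k\Delta R_j+\hat R_j\Delta R_k,\qquad
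\Delta(R_j^2R_k)=R_k\Delta(R_j^2)+\hat R_j^2\Delta R_k,\\
&\Delta(R_jR_kR_l)=R_kR_l\Delta R_j+\hat R_jR_l\Delta R_k
+\hat R_j\hat R_k\Delta R_l ,
\end{align*}
where $j,k,l$ are distinct. The list is complete because \eqref{Gi} contains no
cubes. The first expression is controlled by \eqref{test}. In all the others,
one of the eight functions $v$ is multiplied by one or two transversal waves.
For $\alpha=1/3$, Lemma \ref{lem_tri} yields
\[
\sum[\ff]\le C(1+n\tau^{2/3})\cX+C\,2^{-2n/3}.
\]
For $\alpha>1/3$ it yields $\sum[\ff]\le C\cX$.

\smallskip\noindent{\bf 3. Conclusion.}
For $\alpha=1/3$, we combine this with Lemma \ref{lem_tr} and the first
inequality in \eqref{angle}:
\begin{equation}\label{close}
\cX\le Cd(t_0)+C(\tau^{1/3}+n\tau)\cX+C\,2^{-2n/3}.
\end{equation}
For $\alpha>1/3$ the terms containing $n$ are absent. A fixed small $\tau$ then
gives $d(t)\le Cd(t_0)$ on the strip. Since $d$ is bounded, this also holds when
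$d(t_0)$ is not small. Iteration gives the result with $\theta=1$.

For $\alpha=1/3$, take $\tau\le c/n$ in \eqref{close}, with $c$ small. We find
integers $j,n_1\ge1$ such that, for $n\ge n_1$,
\[
d(t_0)\le2^{-2n/3}\quad\Longrightarrow\quad
d(t)\le2^{-2(n-j)/3}\quad\text{for }0\le t-t_0\le c/n .
\]
If $n\ge\max\{2n_1,4j\}$, we can apply this $\lfloor n/2j\rfloor$ times in a
row, and obtain $d(t)\le2^{-n/3}$ for $0\le t-t_0\le c/4j$. Choose the largest
admissible $n$, or let $n\to\infty$ if $d(t_0)=0$. It follows that
$d(t)\le Cd(t_0)^{1/2}$ on a time interval of fixed length. Again this is
trivial when $d(t_0)$ is not small. Finitely many such intervals cover $[0,T]$.
\qed

\section{Uniqueness among general conservative solutions}\label{sec_weak}

A conservative solution may a priori have unbounded gradient and concentrated
energy. We exclude this by applying an interaction potential to the energy above
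a threshold.

\begin{Lemma}\label{lem_bdd}
If a conservative solution has $R(0)\in L^\infty$, then
$R\in L^\infty([0,T']\times\R)$ for some $T'>0$.
\end{Lemma}

\begin{proof}
{\bf 1.} Let $Z'=C_0Z^2$ and $Z(0)=1+\|R(0)\|_\infty$, with $C_0$ to be chosen.
Take $T'$ so that $Z$ is bounded on $[0,T']$. Put
\[
\sigma_i=(|R_i|-Z)_+,\qquad R_i^\sharp=\sigma_i\operatorname{sgn}R_i,\qquad
\beta(t,\rho)=\rho^2-(|\rho|-Z(t))_+^2 .
\]
The function $\beta$ is $C^1$, and $\beta_\rho$ is bounded. Both $R_i$ and
$(\lambda_i)_x$ lie in $L^\infty_tL^2_x$. Under this condition, the commutator
of $\lambda_i\partial_x$ with a spatial mollifier, applied to $R_i$, tends to
zero in $L^1_{\rm loc}$ \cite[Lemma II.1]{DL}. Hence
\[
\partial_t\beta(t,R_i)+\partial_x\big(\lambda_i\beta(t,R_i)\big)
=\beta_t+\beta_\rho\cN_i+(\lambda_i)_x\beta .
\]
The measure $\nu_i=\mu_i-\beta(t,R_i)\,dx$ vanishes at $t=0$ and satisfies
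$\nu_i\ge\sigma_i^2\,dx$. Subtracting the last identity from the balance law for
$\mu_i$, we get
\[
(\nu_i)_t+(\lambda_i\nu_i)_x=S_i
:=2R_i^\sharp\cN_i+(\lambda_i)_x\sigma_i^2-2Z'\sigma_i .
\]
Here $S_i\in L^1$, being the difference of two integrable sources. Since
$|R_j-R_j^\sharp|\le Z$,
\[
S_i=G_i(\vp,R^\sharp)+O\Big(Z^2\sigma_i+Z\sigma_i\sum_j\sigma_j\Big)
-2C_0Z^2\sigma_i .
\]
As $G_i$ contains no cubes, for $C_0$ large we obtain
\begin{equation}\label{Si}
S_i\le C\sum_j\sigma_j^2+C\sum_{j\ne k}\sigma_j^2\sigma_k .
\end{equation}

\noindent{\bf 2.} Let $m(t)=\sum_i\int_0^t\!\int S_i^+$. This function is
continuous, and it bounds the total mass of the $\nu_i$ up to time $t$. Suppose
$\lambda_j>\lambda_k$. Let $H_\eta$ be a mollification of the Heaviside function
at scale $\eta$, and define
\[
\mathcal W(t)=\iint H_\eta(y-x)\,d\nu_j^t(x)\,d\nu_k^t(y)\ge0 .
\]
The speeds are uniformly $\frac12$-H\"older in $x$. For $\eta$ small and
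$|x-y|\le\eta$, we therefore have $\lambda_j(t,x)-\lambda_k(t,y)\ge c>0$. The
equations for $\nu_j,\nu_k$ give
\[
\mathcal W(t)+c\int_0^t\iint H_\eta'(y-x)\,d\nu_j^s(x)\,d\nu_k^s(y)\,ds
\le m(t)^2 .
\]
Letting $\eta\to0$ and using Fatou's lemma, we find
$\int_0^t\!\int\sigma_j^2\sigma_k^2\le Cm(t)^2$.

\noindent{\bf 3.} If $m(t_1)=0$, then all $\sigma_j$ vanish before time $t_1$.
By \eqref{Si} and the Cauchy--Schwarz inequality, $m=m(t_1+\tau)$ satisfies
\[
m\le C\tau m+Cm(\tau m)^{1/2}.
\]
Thus $m=0$ for small $\tau$. By continuity $m\equiv0$ on $[0,T']$, which means
$|R_i|\le Z$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm_uni}(i)]
Existence is contained in Lemma \ref{lem_loc}. Consider a solution of class
$C^{1,\alpha}$ and a conservative solution on $[0,T]$ with the same data. Let
$[0,t_1]$ be the largest interval on which they agree, and suppose $t_1<T$.

On $[0,t_1]$, the measures $\mu_i$ and $R_i^2\,dx$ solve the same linear balance
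law with a Lipschitz speed, so they coincide. We can thus restart both solutions
at $t_1$. By Lemmas \ref{lem_bdd} and \ref{lem_loc}(i), the conservative
solution is of class $C^{1,\alpha}$ slightly beyond $t_1$. Theorem
\ref{thm_uni}(ii) gives $d=0$ there. Hence $\vp$ and $\psi_t$ agree, and so does
$\psi$. This contradicts the choice of $t_1$.
\end{proof}

\section{The relative shift of three oscillating waves}\label{sec_shift}

Fix $\vp_*\in(0,\pi)$. \emph{From now on
$a,b,q,A,B,\Gamma,\kappa,\lambda_i,\lambda_i'$ denote values at $\vp_*$.}
Variable coefficients are written $a(\vp)$, $\lambda_i(\vp)$, and so on. Let
$\Lambda=1+\max_j\sqrt{K_j}$, which bounds all speeds. Sums and products over
$i,j$ run over $1,2,3$. Set $y_i=x-\lambda_it$ and
\begin{gather*}
(\omega_1,\omega_2,\omega_3)=(2,\,-1-\kappa,\,-1+\kappa),\qquad
(A_1,A_2,A_3)=(A,B,B),\\
k_i=\omega_i/\lambda_i,\qquad \gamma_i=\omega_iA_i .
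\end{gather*}
By \eqref{Gi}, $\Gamma\omega_i$ is the coefficient of $R_1R_2R_3$ in $G_i$. No
$k_i$ vanishes, since $\kappa\ne1$. Moreover
\begin{equation}\label{res}
\sum k_iy_i=0,\qquad k_i\lambda_i'=4\gamma_i .
\end{equation}

\subsection{The feedback kernel}
For $(t,x)\in\R^2$ define
\begin{align*}
\tau_j(t,x)&=\big|\{s\ge0:\ |x-\lambda_js|\le a(t-s)\}\big|,\\
m_{ij}(t,x)&=\int_0^\infty\tau_j(t-s,x-\lambda_is)\,ds,\qquad
\cK=\frac{2\Gamma}a\sum_{i,j}\gamma_i\gamma_jm_{ij}.
\end{align*}

\begin{Lemma}\label{lem_K}
The kernel $\cK$ is supported in $\{|x|\le\Lambda t\}$, is homogeneous of degree
two, satisfies $|\cK|\le Ct^2$, and is continuous at $(1,0)$. For all but
finitely many $\vp_*\in(0,\pi)$ we have $\cK(1,0)\neq0$.
\end{Lemma}

\begin{proof}
The number $m_{ij}(t,x)$ is the area of the set of $(s,s')\in[0,\infty)^2$ such
that
\[
(a\pm\lambda_i)s+(a\pm\lambda_j)s'\le at\pm x\qquad\text{for both signs.}
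\]
This gives the first three claims. For $(t,x)$ near $(1,0)$, the set lies
between two nearby dilates of the set at $(1,0)$, which gives continuity.

At $(1,0)$ these sets are triangles or quadrilaterals, with areas
\begin{gather*}
m_{11}=\frac18,\qquad m_{12}=\frac1{4(1+\kappa)},\qquad
m_{13}=\frac{1+3\kappa}{4(1+\kappa)^2},\\
m_{22}=m_{33}=\frac1{2(1+\kappa)^2},\qquad m_{23}=\frac1{2(1+\kappa)} .
\end{gather*}
Consequently
\[
\sum\gamma_i\gamma_jm_{ij}(1,0)=\frac{(A-B)^2}2+(1-\kappa)B
\Big(B+\frac{(1-\kappa)B-2(1+3\kappa)A}{2(1+\kappa)^2}\Big).
\]
As $\vp_*\to0$, we have $A,B=O(\vp_*)$, $1-\kappa=O(\vp_*^2)$,
$\Gamma\sin\vp_*\to1$, and
\[
A-B=\frac{K_1-K_2}{4K_3}\,\vp_*+O(\vp_*^3).
\]
So $\cK(1,0)\sin\vp_*$ is not identically zero. It is a real analytic function
of $\vp_*\in\R$, and thus has finitely many zeros in $[0,\pi]$.
\end{proof}

\subsection{Expansion of the characteristics}
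Let $e_i(x)$, $p_i(x)$ and $u(t,x)$ be smooth functions with
\begin{equation}\label{ueq}
u_{tt}-a^2u_{xx}=-\sum A_ie_i(y_i).
\end{equation}
One should think of $p_i'$ as an oscillating wave, of $e_i$ as its averaged
energy, and of $u$ as the mean field. Consider the data
\begin{equation}\label{data}
\begin{aligned}
\vp_0&=\vp_*+u(0,\cdot)-\frac{p_1}{2a},&\qquad
\vp_1&=u_t(0,\cdot)+\frac{p_1'}2,\\
\psi_0&=\frac{p_3-p_2}{2qb},& \psi_1&=\frac{p_2'+p_3'}{2q}.
\end{aligned}
\end{equation}
For the corresponding smooth solution, let $\xi_i(t,x)$ be the initial point of
the $i$-characteristic through $(t,x)$. Define
\begin{equation}\label{zTheta}
z_i(t,x)=\lambda_i'\int_0^tu(s,y_i+\lambda_is)\,ds,\qquad
\Theta=\prod p_i'(\xi_i),
\end{equation}
with $\Theta=0$ for $t<0$. Convolutions are taken in $(t,x)$.

\begin{Proposition}\label{prop_shift}
Let $\cT=\{t\ge0,\ |x|+\Lambda t\le\ell\}$ and $I=[-\ell,\ell]$, where
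$\ell\le1$. Assume that
\begin{equation}\label{hyp}
\begin{gathered}
|u|+|\nabla u|+|\nabla^2u|\le\delta^2\ \text{ on }\cT,\qquad
|p_i'|\le\delta,\quad |p_i|\le\delta^4\ \text{ on }I,\\
\Big|\int_J\big((p_i')^2-e_i\big)\,dx\Big|\le\delta^4\quad
\text{for every interval }J\subset I .
\end{gathered}
\end{equation}
If $\delta$ is small, then on $\cT$
\begin{gather}
\xi_i=y_i+O(\delta^2),\qquad \nabla\xi_i=\nabla y_i+O(\delta),\qquad
R_1R_2R_3=\Theta+O(\delta^4),\label{rough}\\
\sum k_i(\xi_i+z_i)=\cK*\Theta+O(\delta^4).\label{shift}
\end{gather}
The constants depend only on $\vp_*$ and the $K_j$. In particular, they do not
depend on $p_i''$.
\end{Proposition}

\begin{proof}
{\bf 1. First bounds.} Let $w=\vp-\vp_*$. At $t=0$,
\begin{gather*}
R_0=O(\delta^2),\qquad R_1=p_1'+u_t-au_x+O(\delta^3),\\
R_2=p_2'+O(\delta^3),\qquad R_3=p_3'+O(\delta^3).
\end{gather*}
Integrating the cross term $p_1'(u_t-au_x)$ by parts, we get
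\begin{equation}\label{e0}
\int_JR_i^2(0,x)\,dx=\int_Je_i\,dx+O(\delta^4),\qquad i=1,2,3 .
\end{equation}
Integration of \eqref{Ri} along characteristics shows that $R$ and $w$ are
$O(\delta)$. It then shows that $R_0=O(\delta^2)$, and that
$R_i=p_i'(\xi_i)+O(\delta^2)$ for $i=1,2,3$. Also
$\partial_x\lambda_i(\vp)=O(\delta)$. This proves the last two claims in
\eqref{rough}.

\smallskip\noindent{\bf 2. An exact d'Alembert formula.}
Fix $X\in\cT$. Let $\mathcal D$ be the region bounded by the $x$ axis and the
backward $0$- and $1$-characteristics from $X$. Let $\mathcal A$ be the
primitive of $a(\cdot)$ which vanishes at $\vp_*$. Integrate the first equation
of \eqref{sys} over $\mathcal D$. Along the two characteristic sides, the flux
is $d\mathcal A(\vp)$. Hence
\begin{equation}\label{dal}
2\mathcal A(\vp(X))=\mathcal A(\vp_0(\xi_0))+\mathcal A(\vp_0(\xi_1))
+\int_{\xi_1}^{\xi_0}\vp_1\,dx+\iint_{\mathcal D}Q .
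\end{equation}
The right side is $O(\delta^2)$, so $w=O(\delta^2)$. All characteristics
therefore stay within $O(\delta^2)$ of straight rays, which completes the proof
of \eqref{rough}.

Likewise, integrate the second equation of \eqref{sys} between the backward
$2$- and $3$-characteristics. The flux along these is $(q^2b)(\vp)\,d\psi$.
Freezing the coefficients costs $O(\delta^3)$, and we obtain
\[
2b\,\psi(X)=b\psi_0(\xi_2)+b\psi_0(\xi_3)+\int_{\xi_2}^{\xi_3}\psi_1\,dx
+O(\delta^3)=O(\delta^3).
\]

\smallskip\noindent{\bf 3. The mixed terms in $Q$.}
By \eqref{sys},
\begin{align*}
R_2R_3&=\big(\psi\,q^2(\vp)\psi_t\big)_t-\big(\psi\,(q^2b^2)(\vp)\psi_x\big)_x,\\
R_0R_1&=(w\vp_t)_t-\big(w\,a^2(\vp)\vp_x\big)_x-wQ .
\end{align*}
The first identity gives $\iint_{\mathcal D}R_2R_3=O(\delta^4)$. In the second,
the sides of $\mathcal D$ contribute $\int w\,a(\vp_*+w)\,dw=O(\delta^4)$. The
base contributes $\int(u-\frac{p_1}{2a})(u_t+\frac{p_1'}2)\,dx$, which is
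$O(\delta^4)$ after $up_1'$ is integrated by parts. Also $wQ=O(\delta^4)$. Thus
$\iint_{\mathcal D}R_0R_1=O(\delta^4)$.

Return to \eqref{dal}. With an error $O(\delta^4)$, we may freeze the
coefficients of $Q$ and drop the terms in $R_0^2$, $R_0R_1$, $R_2R_3$ and $p_1$.
With the same error, we may then replace $\mathcal A(\vp)$ by $aw$, the points
$\xi_0,\xi_1$ by $y_0,y_1$, and $\mathcal D$ by the straight triangle
$\mathcal D_*$ with apex $X$ and base $[y_1,y_0]$. Subtracting d'Alembert's
formula for \eqref{ueq}, we find
\begin{equation}\label{wu}
2a\,(w-u)(X)=-\sum A_i\iint_{\mathcal D_*}\big(R_i^2-e_i(y_i)\big)+O(\delta^4).
\end{equation}

\smallskip\noindent{\bf 4. The energies.}
Define the potential
\[
P(t,x)=\int_0^xR_1(t,y)\,dy-\int_0^t\big(a(\vp)R_1\big)(s,0)\,ds .
\]
Then $P_t+a(\vp)P_x=\int_0^xQ\,dy=O(\delta^2)$ and $P(0,\cdot)=O(\delta^2)$.
Hence $P=O(\delta^2)$. For $i=2,3$, \eqref{bal} gives
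\[
(PR_i^2)_t+\big(\lambda_i(\vp)PR_i^2\big)_x=(\lambda_i-a)R_1R_i^2+O(\delta^4).
\]
So $\iint_\Pi R_1R_i^2=O(\delta^4)$ for every convex polygon $\Pi\subset\cT$.
The terms of \eqref{Gi} which contain $R_0$ are $O(\delta^4)$ pointwise.
Therefore
\[
\iint_\Pi G_i=\Gamma\omega_i\iint_\Pi\Theta+O(\delta^4),\qquad i=1,2,3 .
\]
Let $\{s\}\times J$ be a horizontal section of $\mathcal D_*$. Let $\Pi$ be the
parallelogram swept out by the backward rays of speed $\lambda_i$ from this
section. Integrate \eqref{bal} over $\Pi$. The lateral flux is
$(\lambda_i(\vp)-\lambda_i)R_i^2=O(\delta^4)$. By \eqref{e0},
\[
\int_J\big(R_i^2(s,x)-e_i(x-\lambda_is)\big)\,dx
=\Gamma\omega_i\iint_\Pi\Theta+O(\delta^4).
\]
Now integrate in $s$. A point $X'$ is counted for as long as the forward ray of
speed $\lambda_i$ from $X'$ stays in $\mathcal D_*$, that is, for a time
$\tau_i(X-X')$. Thus \eqref{wu} becomes
\begin{equation}\label{wexp}
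w=\bar w+O(\delta^4),\qquad
\bar w:=u-\frac\Gamma{2a}\sum\gamma_j\,\tau_j*\Theta .
\end{equation}

\smallskip\noindent{\bf 5. The characteristics.}
The function $\tau_j(t,\cdot)$ is bounded by $t$. It is concave on its support,
being the length of the sections of a convex set. Its total variation is
therefore at most $2t$. On $\cT$, the convolution in \eqref{wexp} involves only
values of $\Theta$ in $\cT$. It follows that $\bar w$ is Lipschitz in $x$, with
constant $O(\delta^2)$.

Along an $i$-characteristic, $\dot x=\lambda_i+\lambda_i'\bar w+O(\delta^4)$.
Evaluating $\bar w$ on the straight ray instead costs $O(\delta^4)$. Hence
\[
\xi_i=y_i-z_i+\frac{\lambda_i'\Gamma}{2a}\sum_j\gamma_j\,m_{ij}*\Theta
+O(\delta^4).
\]
Multiplying by $k_i$, summing, and using \eqref{res}, we obtain \eqref{shift}.
\end{proof}

\section{Non-uniqueness of conservative solutions}\label{sec_non}

Fix $\vp_*$ with $\cK(1,0)\ne0$. The times, widths and amplitudes of the
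collisions are
\[
T_n=2^{-n^2},\qquad L_n=T_n^6,\qquad \ve_n=2^{-n^3}.
\]
We construct smooth data which contain the scales $n_0\le n\le M$ and depend on
a phase $\vartheta\in[-\frac\pi2,\frac\pi2]$. Sums over $n$ run over this range,
and $n_0$ is large.

We write $\tO(\ve_n^j)$ for a quantity bounded by $C2^{Cn^2}\ve_n^j$, and $o(1)$
for a quantity which tends to zero as $n\to\infty$. \emph{All such bounds are
uniform in $n_0$, $M$ and $\vartheta$.} For $j>0$ we have
$\sum_{m\ge n}\tO(\ve_m^j)=\tO(\ve_n^j)$.

Near $(T_n,0)$ we use the coordinates
\[
\eta_{i,n}=\frac{y_i+\lambda_iT_n}{L_n},\qquad 0\le i\le3 .
\]
Since the speeds are distinct, there is $C_*\ge1$ such that
$|\eta_{l,n}|\le C_*\max\{|\eta_{i,n}|,|\eta_{j,n}|\}$ for all $l$ and all
$i\ne j$. Choose smooth functions $\chi,\tilde\chi\ge0$, with $\chi(0)>0$, such
that
\[
\operatorname{supp}\chi\subset(-1,1),\qquad
\operatorname{supp}\tilde\chi\subset(-3C_*^2,3C_*^2),\qquad
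\chi^2+\tilde\chi^2=1\ \text{ on }[-2C_*^2,2C_*^2].
\]
The envelope $\chi$ will carry the resonant waves. The envelope $\tilde\chi$
will carry non-resonant waves, whose only role is to make the averaged energies
constant near the collision. Put
\[
\cT_n=\{t\ge0,\ |x|+\Lambda t\le3\Lambda T_n\},\qquad
W_n=\{|\eta_{i,n}|\le4C_*^2,\ i=1,2,3\}\subset\cT_n .
\]
Finally, let $c_0=\frac14\iint\prod\chi(y_i)\,dx\,dt>0$, and define the real
number $N_n$ by
\begin{equation}\label{Nn}
c_0\,\cK(1,0)\,N_nT_n^2\,\ve_{n+1}^3L_{n+1}^2=-\frac\pi2 .
\end{equation}
Then $N_n=\tO(\ve_n^{-3})$ and $1/N_n=\tO(\ve_n^3)$. Moreover
\begin{equation}\label{small}
N_n\ve_n^3L_n^4=o(1),\qquad N_nT_n^2\sum_{m\ge n+2}\ve_m^3L_m^2=o(1).
\end{equation}
The second relation is immediate from \eqref{Nn}. For the first, the base two
logarithm of the absolute value is
\[
2n^2+3(n+1)^3+12(n+1)^2-3n^3-24n^2+O(1)=-n^2+O(n).
\]

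\subsection{Construction of the mean field}
Let
\[
e_i(x)=\frac12\sum_n\ve_n^2\,(\chi^2+\tilde\chi^2)
\Big(\frac{x+\lambda_iT_n}{L_n}\Big).
\]
We call the interval $|x+\lambda_iT_n|\le3C_*^2L_n$ the $n$-th \emph{packet} of
family $i$. The packets of one family are disjoint. The base of $\cT_n$ contains
the packets with index $m\ge n$, and misses the others.

The shifts $z_i$ are quadratic in $\ve_n$, and so may be much larger than the
wavelength $1/|N_n|$. To preserve the resonance, we arrange that $\sum k_iz_i$
splits into functions of $y_1$, $y_2$ and $y_3$. This is a linearized form of
the resonance condition for three curved phases in \cite{JMR}.

\begin{Lemma}\label{lem_u}
There are a smooth solution $u$ of \eqref{ueq}, with data supported in the base
of $\cT_{n_0}$, and smooth functions $h_{i,n}(y)$, defined for
$|y+\lambda_iT_n|\le T_n$, with the following properties.
\begin{itemize}
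\item[(i)] For each $j\ge0$, we have $\nabla^ju=\tO(\ve_n^2)$ on $\cT_n$, and
$h_{i,n}^{(j)}=\tO(\ve_n^2)$.
\item[(ii)] $\sum k_iz_i=\sum h_{i,n}(y_i)$ on
$V_n:=\{|\eta_{i,n}|\le1,\ i=1,2,3\}$.
\end{itemize}
\end{Lemma}

\begin{proof}
{\bf 1.} Let $u^\flat$ solve \eqref{ueq} with zero data. Set
\[
Y(t,x)=\frac{A+2B}{4(a^2-b^2)}\,(x^2+b^2t^2),\qquad
\Omega_n(\rho)=\{|\eta_{0,n}|\le\rho,\ |\eta_{1,n}|\le\rho\}.
\]
On $\Omega_n(2C_*)$, the right side of \eqref{ueq} equals
$-\frac12(A+2B)\ve_n^2$. Also $Y_{tt}-a^2Y_{xx}=-\frac12(A+2B)$. Hence, on this
set,
\[
u^\flat-\ve_n^2Y(t-T_n,x)=f_n(\eta_{0,n})+g_n(\eta_{1,n}),
\]
where $f_n,g_n$ are smooth and $g_n(0)=0$. Take
$\zeta\in C_c^\infty(-2C_*,2C_*)$ with $\zeta=1$ on $[-C_*,C_*]$, and put
\[
u=u^\flat-\sum_n\Big((\zeta f_n)(\eta_{0,n})+(\zeta g_n)(\eta_{1,n})\Big).
\]
We have subtracted free waves, so $u$ solves \eqref{ueq}. The $m$-th term is
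supported in two strips of width $O(L_m)$ through $(T_m,0)$. These strips miss
$\Omega_n(C_*)$ if $m\ne n$, and they miss $\cT_n$ if $m<n$. Thus
\begin{equation}\label{uY}
u=\ve_n^2Y(t-T_n,x)\qquad\text{on }\Omega_n(C_*)\supset V_n .
\end{equation}
By d'Alembert's formula, $\nabla^ju^\flat=\tO(\ve_n^2)$ on $\cT_n$. The same
bound follows for $f_n$, $g_n$, $u$ and $z_i$.

\smallskip\noindent{\bf 2.}
Consider the homogeneous cubics $Z_i=\lambda_i'\int_0^tY(s,y_i+\lambda_is)\,ds$.
With the constant coefficient operators $D_i=\partial_t+\lambda_i\partial_x$, we
have $D_iZ_i=\lambda_i'Y$ and $D_jD_l(x^2+b^2t^2)=2(b^2+\lambda_j\lambda_l)$. By
\eqref{res}, $D_1D_2D_3\sum k_iZ_i$ is a constant multiple of
\[
\gamma_1(b^2-b^2)+\gamma_2(b^2-ab)+\gamma_3(b^2+ab)
=abB(1-\kappa^2)-abB(1-\kappa^2)=0 .
\]
On the four-dimensional space of homogeneous cubics, $D_1D_2D_3$ is a nonzero
functional. Its kernel is spanned by $y_1^3,y_2^3,y_3^3$. Hence
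$\sum k_iZ_i=\sum c_iy_i^3$ for some constants $c_1,c_2,c_3$.

The ray of speed $\lambda_i$ from a point of $V_n$ meets the line $t=T_n$ at
$x=L_n\eta_{i,n}$. This point also lies in the convex set $V_n$. So, by
\eqref{uY},
\[
z_i(t,x)=z_i(T_n,y_i+\lambda_iT_n)+\ve_n^2Z_i(t-T_n,x)\qquad\text{on }V_n .
\]
The lemma holds with
$h_{i,n}(y)=k_iz_i(T_n,y+\lambda_iT_n)+c_i\ve_n^2(y+\lambda_iT_n)^3$.
\end{proof}

\subsection{Construction of the oscillations}
Let $\vartheta_M=\vartheta$, and $\vartheta_n=0$ for $n<M$. Define
\begin{gather*}
\Phi_{i,n}(x)=N_n\big(k_ix+h_{i,n}(x)\big)+\tfrac13\vartheta_n,\\
p_i(x)=-\sum_n\frac{\ve_n}{N_nk_i}
\Big(\chi\cos\Phi_{i,n}+\frac{\tilde\chi}{i+1}\cos\big((i+1)\Phi_{i,n}\big)\Big),
\end{gather*}
where $\chi,\tilde\chi$ are evaluated at $(x+\lambda_iT_n)/L_n$. On the $n$-th
packet we have $p_i=\tO(\ve_n^4)$, $p_i''=\tO(\ve_n^{-2})$, and
\begin{equation}\label{pprime}
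p_i'=\ve_n\Big(\chi\sin\Phi_{i,n}+\tilde\chi\sin\big((i+1)\Phi_{i,n}\big)\Big)
+\tO(\ve_n^3).
\end{equation}
The $n$-th term of $p_i$ thus has $C^{1,\alpha}$ norm $\tO(\ve_n^{1-3\alpha})$.
Consequently, for every $\alpha<1/3$, the data \eqref{data} satisfy
\begin{equation}\label{unif}
\|(\vp_0-\vp_*,\psi_0)\|_{C^{1,\alpha}}+\|(\vp_1,\psi_1)\|_{C^\alpha}
=\tO(\ve_{n_0}^{1-3\alpha}).
\end{equation}
For $n_0$ large, Lemma \ref{lem_loc} gives smooth solutions $U^{M,\vartheta}$ on
$[0,T]\times\R\supset\cT_{n_0}$. For each $\alpha<1/3$, they are bounded in
$C^{1,\alpha}$ uniformly in $M$ and $\vartheta$. They equal $(\vp_*,0)$ outside
a fixed compact set.

We claim that \eqref{hyp} holds on $\cT_n$ with
\[
\delta=\delta_n:=\ve_n^{9/10}.
\]
Only the last condition needs comment. By \eqref{pprime}, on the $m$-th packet
$(p_i')^2-e_i$ equals $\tO(\ve_m^4)$ plus finitely many terms
$\ve_m^2g\cos(l\Phi_{i,m})$. Here $l\ne0$, and $g$ is a constant multiple of a
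product of two envelopes. Since
\[
\cos(l\Phi_{i,m})=\frac{\partial_x\sin(l\Phi_{i,m})}{lN_mk_i}+\tO(\ve_m^2),
\]
the integral of such a term over any interval is $\tO(\ve_m^4)$. Summing over
$m\ge n$ proves the claim. Note that
\begin{equation}\label{delta}
N_n\delta_n^4=o(1),\qquad \delta_n^4=o(\ve_n^3),\qquad \delta_n^2=o(L_n).
\end{equation}

\subsection{The recursion for the exchanged energy}
For a $C^1$ pair $U=(\vp,\psi)$, set
\[
s_n(U)=-\frac1{c_0\ve_n^3L_n^2}\iint_{W_n}R_1R_2R_3\,dx\,dt .
\]

\begin{Lemma}\label{lem_rec}
Let $s_n=s_n(U^{M,\vartheta})$ for $n_0\le n\le M$, and $s_{M+1}=0$. Then
\[
s_n=\sin\Big(\vartheta_n+\frac\pi2s_{n+1}\Big)+o(1),\qquad n_0\le n\le M .
\]
\end{Lemma}

\begin{proof}
{\bf 1. The support of $\Theta$.}
Suppose $\Theta(t,x)\ne0$. Then each $\xi_i$ lies in a packet of family $i$, with
some index $m_i$. Let $m=\min m_i$. The twist speeds are close to $\pm b$, and
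$\xi_2\le x\le\xi_3$. Hence $t\le\frac54T_m$ and $|x|\le\frac54\Lambda T_m$, so
that $(t,x)\in\cT_m$.

By \eqref{rough} on $\cT_m$, we have $y_i=-\lambda_iT_{m_i}+O(L_m)$. Then
\eqref{res} gives $\sum\omega_iT_{m_i}=O(L_m)$. If only one or two of the $m_i$
were equal to $m$, this sum would be $\pm\omega_jT_m+O(T_{m+1})$ for some $j$,
which is impossible. So $m_1=m_2=m_3=m$, and $(t,x)\in W_m$ by \eqref{rough} and
\eqref{delta}.

Thus, inside $\cT_n$, the function $\Theta$ is supported in the disjoint sets
$W_m$, $n\le m\le M$. By \eqref{pprime}, \eqref{rough} and \eqref{delta},
\begin{equation}\label{Wm}
\Theta=O(\ve_m^3)\ \text{ on }W_m,\qquad
\iint_{W_m}\Theta=-c_0\ve_m^3L_m^2\big(s_m+o(1)\big).
\end{equation}

\smallskip\noindent{\bf 2. The resonant phase.}
We evaluate $N_n\cK*\Theta$ at a point $X\in W_n$. The set $W_n$ itself
contributes $O(|N_n|\ve_n^3L_n^4)$. Each $W_m$ with $m\ge n+2$ contributes
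$O(|N_n|T_n^2\ve_m^3L_m^2)$. By \eqref{small}, these terms add up to $o(1)$.

For $X'\in W_{n+1}$ we have $(X-X')/T_n=(1,0)+o(1)$. Lemma \ref{lem_K} gives
$\cK(X-X')=T_n^2(\cK(1,0)+o(1))$. By \eqref{Wm} and \eqref{Nn},
\[
N_n\,\cK*\Theta=\frac\pi2s_{n+1}+o(1)\qquad\text{on }W_n .
\]
Moreover $h_{i,n}(\xi_i)=h_{i,n}(y_i)+O(\delta_n^4)$. Using Lemma
\ref{lem_u}(ii), \eqref{shift} and \eqref{delta}, we find on $V_n$
\begin{equation}\label{phase}
\sum\Phi_{i,n}(\xi_i)=\vartheta_n+N_n\sum k_i(\xi_i+z_i)+o(1)
=\vartheta_n+\frac\pi2s_{n+1}+o(1).
\end{equation}

\smallskip\noindent{\bf 3. The exchanged energy.}
By \eqref{pprime}, \eqref{rough} and \eqref{delta}, on $W_n$
\[
\ve_n^{-3}\Theta=\prod\Big(\chi(\eta_{i,n})\sin\Phi_{i,n}(\xi_i)
+\tilde\chi(\eta_{i,n})\sin\big((i+1)\Phi_{i,n}(\xi_i)\big)\Big)+o(1).
\]
Expand the product into terms $g\,e^{\sqrt{-1}\,\Psi}$, where
\[
\Psi=\sum l_i\Phi_{i,n}(\xi_i),\qquad l_i\in\{\pm1,\pm(i+1)\}.
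\]
Each $g$ is supported in $W_n$ and satisfies $|g|+L_n|\nabla g|\le C$. By
\eqref{rough},
\[
\nabla\Psi=N_n\big(\mathbf v+O(\delta_n)\big),\qquad
\mathbf v=\sum l_ik_i\nabla y_i .
\]
Up to a factor, \eqref{res} is the only linear relation among the $\nabla y_i$.
So $\mathbf v=0$ only if $l_1=l_2=l_3=\pm1$. In all other cases,
\[
e^{\sqrt{-1}\,\Psi}=
\frac{\mathbf v\cdot\nabla e^{\sqrt{-1}\,\Psi}}{\sqrt{-1}\,N_n|\mathbf v|^2}
+O(\delta_n),
\]
and the integral of the term is $O(L_n/|N_n|+\delta_nL_n^2)=o(L_n^2)$.

The two remaining terms add up to
\[
-\frac14\prod\chi(\eta_{i,n})\,\sin\Big(\sum\Phi_{i,n}(\xi_i)\Big),
\]
which is supported in $V_n$. By \eqref{phase}, its integral is
$-c_0L_n^2\big(\sin(\vartheta_n+\frac\pi2s_{n+1})+o(1)\big)$. Comparison with
\eqref{Wm} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm_non}}
Fix $n_0$ so large that the error in Lemma \ref{lem_rec} is at most $1/5$, and
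that \eqref{unif} is as small as required. If $s\in[\frac12,\frac32]$, then
$\sin\frac{\pi s}2\in[\frac1{\sqrt2},1]$, and $\frac1{\sqrt2}-\frac15>\frac12$.
Downward induction from $n=M$ therefore gives
\begin{equation}\label{pm}
\pm s_n\big(U^{M,\pm\pi/2}\big)\in\big[\tfrac12,\tfrac32\big],
\qquad n_0\le n\le M .
\end{equation}

\smallskip\noindent{\bf 1. The datum.}
By \eqref{unif}, along a sequence $M_j\to\infty$ the data of $U^{M_j,0}$
converge in $C^{1,\alpha}\times C^\alpha$ for every $\alpha<1/3$. Outside any
neighborhood of $x=0$ only finitely many scales occur, so all derivatives are
bounded there uniformly in $M$. The limit datum thus satisfies (i).

The phase $\vartheta$ enters only the $M$-th terms of the $p_i$, whose
$C^{1,\alpha}$ norms tend to zero. Hence the data of $U^{M_j,\vartheta}$
converge to this same datum, uniformly in $\vartheta$.

\smallskip\noindent{\bf 2. The solutions.}
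For any choice of phases $\vartheta^j$, a subsequence of $U^{M_j,\vartheta^j}$
converges in $C^1([0,T]\times\R)$, by the Arzel\`a--Ascoli theorem. The limit is
a weak solution with the above datum, of class $C^{1,\alpha}$ for every
$\alpha<1/3$. It is conservative by Lemma \ref{lem_loc}(i), and it satisfies
(iii) by construction. Each functional $s_n$ is continuous under $C^1$
convergence.

Taking $\vartheta^j=\pm\pi/2$, we obtain two solutions $U^\pm$. By \eqref{pm},
$\pm s_n(U^\pm)\ge\frac12$ for all $n\ge n_0$. They therefore differ in every
$W_n$, and so on every interval $[0,\tau]$.

Finally, let $\sigma\in[-\frac12,\frac12]$. For fixed $M$, the map
$\vartheta\mapsto s_{n_0}(U^{M,\vartheta})$ is continuous. By \eqref{pm}, there
are phases $\vartheta^j$ with $s_{n_0}(U^{M_j,\vartheta^j})=\sigma$. The
resulting limit $U^\sigma$ satisfies $s_{n_0}(U^\sigma)=\sigma$. Different
values of $\sigma$ give different solutions, which proves (ii). \qed

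\end{document}
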